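# Warped cones and systolic freedom modulo two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed manifold of dimension at least three is systolically free modulo 2 in every pair of complementary dimensions. When both dimensions are at least two, the freedom follows a power law for metrics of bounded geometry. This applies in particular to $S^2\times S^2$, $\mathbb{CP}^2$ and the 4‑torus. In dimensions $(1,n-1)$, where a power law is impossible, we gain a logarithm. The construction starts from Vigolo's computation of the discrete fundamental groups of warped cones.

## 1. Introduction

The $k$‑systole of a closed Riemannian manifold is the infimum of the volumes of the $k$‑cycles that do not bound. Throughout this paper cycles and homology have coefficients in $\mathbb Z/2$, unless stated otherwise. We denote the $k$‑systole by $\operatorname{sys}_k(M,g)$, and set it equal to $\infty$ when $H_k(M)=0$.

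Let $p+q=n$ and let $M$ be an $n$‑manifold with $H_p(M)\neq0$. A basic question of systolic geometry asks whether there is a constant $C$ such that
$$\operatorname{sys}_p(M,g)\operatorname{sys}_q(M,g)\le C\operatorname{Vol}(M,g)\tag{1.1}$$
for every metric $g$. If there is none, $M$ is called *$(p,q)$‑free*. Surfaces satisfy (1.1) [Gro83]. We will show that no manifold of higher dimension does.

### 1.1. Systolic freedom

With integer coefficients, and disregarding torsion classes, freedom is known to be the rule [BK98, BKS98, KS01]. The lower bounds in those works come from calibrations, which say nothing about cycles modulo 2. Gromov had conjectured that (1.1) survives modulo 2 (see [Gro96, Fre99]).

Freedman refuted this by showing that $S^1\times S^2$ and $S^2\times S^2$ are free [Fre99]. The gain in his construction is the square root of a logarithm [FML02]. Chen later treated $\mathbb{RP}^3\#\mathbb{RP}^3$ [Che]. To the best of our knowledge, the question has remained open for general manifolds, including $\mathbb{RP}^3$ and $\mathbb{CP}^2$. We refer to [CK03] for a survey.

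To measure the amount of freedom one has to fix a scale. A metric has *bounded geometry* if $|\sec|\le1$ and its injectivity radius is at least $1$. A sequence of such metrics with diverging volume has *power‑law freedom* if $\operatorname{sys}_p\operatorname{sys}_q\ge \operatorname{Vol}^{1+\varepsilon}$ for some $\varepsilon>0$.

Freedman and Hastings [FH21] obtained power‑law freedom on a sequence of 11‑manifolds, built from quantum codes such as those of [HHO21]. This leaves open whether it occurs on a prescribed manifold, or in dimension four. In the other direction, Alpert, Balitskiy and Guth [ABG] proved that it never occurs for $(p,q)=(1,n-1)$.

### 1.2. Warped cones and discrete fundamental groups

Let a finite set $S$ of isometries act on a compact manifold. The level set $t$ of Roe's warped cone [Roe05] is obtained by scaling the metric by $t$ and then allowing jumps of length one from $x$ to $s(x)$, for $s\in S$. If the action has a spectral gap, the level sets are expanders [Vig19a].

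Vigolo [Vig19b] computed their discrete fundamental groups at scale $\theta$, in which loops of length comparable to $\theta$ are declared trivial. The answer does not depend on $t$ once $t$ is large. Moreover, a generator with a fixed point dies: all of its jumps can be slid to that point.

Consider a group of rotations of $\mathbb{RP}^2$ that contains no half‑turn. Then the discrete fundamental group is $\mathbb Z/2$ at every scale, and we use both sides of this equality.

* The group is no smaller than $\mathbb Z/2$. So the level sets have an expanding double cover which is trivial over short loops. This makes two complementary systoles large.
* The group is no larger than $\mathbb Z/2$. So the handles in a thickening of a level set can be cancelled by short surgeries. This lets us implant the level set in a given manifold without changing its topology or losing bounded geometry.

### 1.3. Main results

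The construction just described gives the following.

**Theorem 1.1.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge3$ with $H_1(M)\ne0$. There are a constant $c>0$ and metrics $g_j$ of bounded geometry on $M$, with volumes $V_j\to\infty$, such that*
$$\operatorname{sys}_1(M,g_j)\ge c\log V_j,\qquad \operatorname{sys}_{n-1}(M,g_j)\ge cV_j .$$

We then turn this freedom into a local statement. We write $|T|_h$ for the mass of a chain $T$ in a metric $h$, and $|T|$ for its Euclidean mass.

**Theorem 1.2.** *For every $n\ge3$ and $\varepsilon>0$ there is a smooth Riemannian metric $h$ of volume at most $\varepsilon$ on the cube $[0,1]^n$ with the following property. If $2\le k\le n-1$ and $T$ is a $k$‑chain in the cube whose boundary lies in the boundary of the cube, then there is a chain $T'$ in the cube with $\partial T'=\partial T$ and $|T'|\le |T|_h$.*

For $k=1$ this is false, by Besicovitch's inequality. Inserting such cubes at smaller and smaller scales yields our main result.

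**Theorem 1.3.** *For every $n\ge3$ there is $\alpha>0$ such that every closed smooth $n$‑manifold $M$ carries metrics $g_j$ of bounded geometry, with volumes $V_j\to\infty$, satisfying*
$$\operatorname{sys}_k(M,g_j)\ge V_j^{\frac kn+\alpha}\qquad\text{for all }2\le k\le n-1 .$$

Together with [ABG], Theorems 1.1 and 1.3 decide both questions of Section 1.1.

**Corollary 1.4.** *Let $M$ be a closed connected smooth manifold of dimension $p+q\ge3$, where $p,q\ge1$ and $H_p(M)\neq0$. Then $M$ is $(p,q)$‑free. It admits metrics with power‑law freedom if and only if $p,q\ge2$.*

The exponent $\alpha$ given by the proof is very small, and we do not know its best value.

### 1.4. Related work

Expanders were realised inside manifolds of fixed topology by Papasoglu–Swenson [PS] and, with bounded geometry, by Adiprasito–Lackenby–Souto–Yashfe [ALSY]. A logarithmic gain like that of Theorem 1.1 is known for quotients of buildings [EKZ20], whose topology varies.

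The idea that cells of low dimension can be made large at no cost in volume comes from [BK98, BKS98], and we use it in Lemmas 5.1 and 6.1. For $S^2\times S^2$, Lemma 5.1 is Freedman's theorem. That lemma is the only point at which Theorem 1.1 enters the proof of Theorem 1.3, and it could also be deduced from Freedman's examples.

Alternating a fixed gain with a step that restores locality is a familiar scheme in coding theory; see for instance [GG].

### 1.5. Organisation of the paper

Section 2 collects the facts about chains that we need. In Section 3 we study the level sets of a warped cone over $\mathbb{RP}^2$, and in Section 4 we prove Theorem 1.1. Section 5 deduces freedom for products of spheres. Theorems 1.2 and 1.3 are proved in Sections 6 and 7.

## 2. Conventions and preliminaries

The letters $c$ and $C$ denote positive constants which may change from line to line. In Sections 3 and 4 they may depend on $M$ but not on $t$. In Section 6 they depend only on $n$.

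### 2.1. Chains

A *chain* is a compactly supported rectifiable flat chain modulo 2 of finite mass [Fle66, Fed69]. These chains include the Lipschitz singular ones and compute the usual homology. We write $T\llcorner U$ for the restriction of $T$ to $U$. A chain in $\mathbb R^n$ is *cellular* if it is a sum of faces of the unit grid. We use three standard facts.

**(F1) Slicing.** Let $u$ be Lipschitz and let $\partial T$ lie in $\{u\le a\}$. For almost every $s>a$, the cycle $Z_s=\partial(T\llcorner\{u>s\})$ lies in $\{u=s\}$, and
$$\int_a^b|Z_s|\,ds\le \operatorname{Lip}(u)\,\big|T\llcorner\{a<u<b\}\big| .$$

**(F2) Deformation.** Every cycle $Z$ in $\mathbb R^n$ can be written as $Z'+\partial R$, with $Z'$ cellular and $|R|\le C|Z|$. In a compact polyhedron or a closed Riemannian manifold, every cycle of sufficiently small mass is a boundary. Moreover, every boundary $Z$ there bounds a chain of mass at most $K|Z|$, where $K$ depends only on the space.

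**(F3) Dual grids** [Whi99]. For $y\in(0,1)^n$, the grid with vertices $\mathbb Z^n+y$ is dual to the unit grid. Give each $k$‑face of the unit grid, as its coefficient, the intersection number of a $k$‑chain $T$ with the dual face. For almost every $y$ this defines a cellular chain $P_yT$, and $\partial P_yT=P_y\partial T$. Cellular chains are fixed by $P_y$.

### 2.2. Semi‑metrics

A *semi‑metric* is a smooth field $q$ of positive semidefinite quadratic forms. The mass $|T|_q$ and the volume $\operatorname{Vol}(q)$ are defined by the usual integrals. For a smooth map $f$ we have $|f_*T|_q\le|T|_{f^*q}$.

By Minkowski's inequality, $\det^{1/k}$ is superadditive on positive semidefinite $k\times k$ matrices. So $\det^{1/2}$ is superadditive when $k\ge2$, and
$$|T|_{q+q'}\ge|T|_q+|T|_{q'}\qquad\text{for $k$-chains with }k\ge2. \tag{2.1}$$

Suppose that $q$ is only smooth on each simplex of a smooth triangulation of a closed manifold. Then there is a smooth Riemannian metric $g\ge q$ whose volume is arbitrarily close to $\operatorname{Vol}(q)$. To construct it, cut $q$ off near the codimension one skeleton. Add a large multiple of a background metric on a thin neighbourhood of that skeleton, and a small multiple everywhere.

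## 3. Level sets of a warped cone over the projective plane

Let $S$ consist of the three rotations of $S^2$ through the angle $\arccos(-3/5)$ about the coordinate axes. Their matrices have entries in $\frac15\mathbb Z$. They generate a free group, whose action on $S^2$ has a spectral gap [LPS86]. In particular, if $\mu$ is the uniform probability measure and $\mu(\Omega)=1/2$, then
$$\mu(\Omega\smallsetminus s^{-1}\Omega)\ge c\quad\text{for some }s\in S. \tag{3.1}$$

Let $t$ be a large power of two. Divide the boundary of $[-t,t]^3$ into unit squares and project it radially to $S^2$. The resulting *grid* has about $t^2$ vertices, up to a constant factor. Its graph metric is comparable to $t$ times the spherical distance.

For each vertex $x$ and each $s\in S$, choose a vertex $x_s$ nearest to $s(x)$, in such a way that $(-x)_s=-x_s$. Add a new edge from $x$ to $x_s$, called a *jump*. Let $\widetilde G_t$ be the resulting graph, and let $G_t$ be its quotient by the antipodal map.

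The graphs $G_t$ have bounded degree, and they discretise the level sets of the warped cone over $\mathbb{RP}^2$. A closed path in $G_t$ is *even* if it lifts to a closed path in $\widetilde G_t$.

**Lemma 3.1.** *Every closed path in $G_t$ of length at most $c\log t$ is even.*

*Proof.* Suppose that a path of length $j$ in $\widetilde G_t$ joins $x$ to $-x$. Up to an error of $C/t$, each step applies either the identity or an element of $S^{\pm1}$. These maps are isometries, so the errors add up. Hence $\|w(x)+x\|\le Cj/t$ for some word $w$ of length at most $j$.

The rotation $w$ is not a half‑turn, because the group is free. So $\det(1+w)$ is a non‑zero element of $5^{-3j}\mathbb Z$. The singular values of $1+w$ are at most $2$, and therefore $\|w(x)+x\|\ge 5^{-3j}/4$. The two inequalities force $j>c\log t$. ∎

**Lemma 3.2.** *Let $A$ be a set of vertices of $\widetilde G_t$ containing exactly one vertex of each antipodal pair. Then at least $ct^2$ edges join $A$ to its complement.*

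*Proof.* Let $\Omega$ be the set of points whose nearest vertex lies in $A$. Then $\mu(\Omega)=1/2$, and we choose $s$ as in (3.1).

Let $z\in\Omega\smallsetminus s^{-1}\Omega$ have nearest vertex $x$. The vertex nearest to $s(z)$ is not in $A$, and it is at bounded distance from $x_s$. So there is an edge leaving $A$ within bounded distance of $x$. Each vertex $x$ accounts for a set of points $z$ of measure at most $C/t^2$, and the degrees are bounded. The claim follows. ∎

The next proposition is a combinatorial version of the mechanism by which fixed points kill generators in [Vig19b]. A family of 2‑complexes has *bounded complexity* if there is a common bound on the vertex degrees, on the lengths of the attaching paths, and on the number of times that these paths cross any one edge.

**Proposition 3.3.** *The graph $G_t$ is the 1‑skeleton of a 2‑complex of bounded complexity whose 2‑cells are attached along even paths. This complex collapses onto the equator of the grid, which is a cycle of length $4t$.*

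*Proof.* Fix a spanning tree $\mathcal T$ of the grid on $\mathbb{RP}^2$. We attach three kinds of cells, describing their boundaries in $\widetilde G_t$.

1. All the squares of the grid on $\mathbb{RP}^2$ but one.
2. For each $s\in S$, choose a vertex $x$ nearest to a fixed point of $s$. Attach a cell along the $s$‑jump at $x$, followed by a shortest grid path from $x_s$ back to $x$.
3. For each $s\in S$ and each edge $xy$ of $\mathcal T$, attach a cell along the following loop: the edge $xy$, the $s$‑jump at $y$, a shortest grid path from $y_s$ to $x_s$, and the $s$‑jump at $x$ reversed.

These paths are even, and the complexity is bounded.

Fix $s$ and root $\mathcal T$ at the vertex chosen in (2). The $s$‑jump at a leaf other than the root lies on a single cell, so it can be collapsed together with that cell. Working towards the root, we remove all the $s$‑jumps. The last one is removed with the cell from (2).

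We are left with the grid and the squares from (1). The complement of the equator is a disc. Collapse the squares along a spanning tree of the dual graph of this disc, starting from the missing square. What remains is a connected graph of Euler characteristic zero which contains the equator, and hence collapses onto it. ∎

## 4. Freedom in dimension and codimension one

*Proof of Theorem 1.1.* **The complex.** Let $\ell$ be a power of two comparable to $\log t$, and small enough that Lemma 3.1 applies to paths of length $\ell$.

Attach a chain of mapping cylinders to the equator of the complex from Proposition 3.3. The first $\ell$ are cylinders of the identity. Each later one is the cylinder of a map that contracts every other edge. We stop when we reach a cycle $\gamma$ of length $\ell$. Call the union of the cylinders the *neck*, and the whole complex $X$.

The complex $X$ has bounded complexity and $O(t^2)$ cells, and it collapses onto $\gamma$. Thus $H_1(X)=\mathbb Z/2$, and a closed path in $G_t$ is null‑homologous in $X$ exactly when it is even.

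Choose disjoint embedded loops $\gamma_1,\dots,\gamma_r$ in $M$ which form a basis of $H_1(M)$. Choose a metric $g_0$ in which each $\gamma_i$ is a geodesic of length one with a flat tubular neighbourhood, whose holonomy is trivial or a reflection. Give $M$ the metric $\ell^2g_0$, and glue a copy $X_i$ of $X$ to each $\gamma_i$ along $\gamma$. The resulting space $Y$ collapses onto $M$.

**The manifold.** Form an $(n+1)$‑manifold $W$ from $M\times[0,1]$ by attaching one handle on the upper side for each cell of $Y$ outside $M$.

We attach the 1‑handles so that the orientation character is the pull‑back of that of $M$ under the retraction $Y\to M$. Let $N_0$ be the upper boundary at this stage. Since $n\ge3$, the attaching paths of the 2‑cells can be realised by disjoint embedded circles in $N_0$, running once over a 1‑handle for each passage along its edge. These circles preserve orientation, so they can be framed. Attach the 2‑handles along them, and let $N$ be the new upper boundary.

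Each elementary collapse of $Y$ removes a pair of handles in cancelling position, on which no remaining handle is attached. Hence $W\cong M\times[0,1]$. In particular $N$ is diffeomorphic to $M$, and the natural map $N\to Y$ is an isomorphism on homology.

**The metric.** The manifold $N_0$ is assembled from $(M,\ell^2g_0)$, a sphere for each new vertex and a tube for each new edge. Only the flat neighbourhoods of the loops $\gamma_i$ are affected in $M$.

Because the complexity is bounded, we can take these pieces from a finite list of Riemannian models, independent of $t$. This includes the framed arcs of the attaching circles that run through them. Each surgery then takes place in a thin tube of one of finitely many isometry types, and we choose one metric on $D^2\times S^{n-2}$ for each type.

After multiplication by a fixed constant, the resulting metric on $N$ has bounded geometry. Its volume $V$ satisfies $ct^2\le V\le C(t^2+\ell^n)\le Ct^2$.

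**The 1‑systole.** A loop of length $\lambda$ in $N$ is homologous in $Y$ to a loop of length at most $C(\lambda+1)$ which lies in the union of $M$ with the 1‑skeleta of the $X_i$. Suppose that this second loop has length less than $\ell\min\{1,\operatorname{sys}_1(M,g_0)\}$.

If it meets a copy of $G_t$, then it stays in the union of that copy with the first $\ell$ cylinders. This union retracts to $G_t$ without increasing lengths. So the loop is null‑homologous by Lemma 3.1.

Otherwise it lies in the union of $M$ with the necks, which retracts to $(M,\ell^2g_0)$ without increasing lengths. Again it is null‑homologous. Therefore $\operatorname{sys}_1(N)\ge c\ell\ge c\log V$.

**The $(n-1)$‑systole.** Let $T$ be an $(n-1)$‑cycle in $N$ that does not bound. Its Poincaré dual is a non‑zero class in $H^1(N)=H^1(Y)$, so it is non‑zero on some $\gamma_i$. Let $\widetilde N\to N$ be the corresponding double cover. Over the copy of $G_t$ in $X_i$, it is the cover induced by $\widetilde G_t\to G_t$.

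The preimage of $T$ bounds a set $E\subset\widetilde N$. The deck transformation exchanges $E$ with its complement, for otherwise $T$ would bound.

For a vertex or edge $v$ of this copy of $G_t$, let $N_v$ be the corresponding piece of $N_0$ with the surgery tubes removed. It is connected because $n\ge3$. For each vertex $v$, choose a lift of $N_v$ in which $E$ occupies at least half of the volume. This defines a set $A$ as in Lemma 3.2.

Consider an edge $e=vw$ of $\widetilde G_t$ which leaves $A$. In the corresponding lift of $N_v\cup N_e\cup N_w$, both $E$ and its complement have volume at least $c$. By the relative isoperimetric inequality for finitely many models, $\partial E$ has mass at least $c$ there. These regions have bounded overlap, so Lemma 3.2 gives $|T|\ge ct^2\ge cV$. ∎

## 5. Products of spheres

**Lemma 5.1.** *Let $\Sigma=S^{k_1}\times\dots\times S^{k_s}$, where $s\ge2$ and all $k_a\ge2$. For every $\varepsilon>0$ there is a metric on $\Sigma$ of volume at most $\varepsilon$ in which, for each $a$, every $k_a$‑cycle of odd degree over the $a$‑th factor has mass at least one.*

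*Proof.* The factors after the second can be given round metrics of volume one. So we may assume that $\Sigma=S^p\times S^q$. Put $n=p+q$.

**An auxiliary manifold.** By Theorem 1.1 and rescaling, $S^1\times S^q$ has metrics with $\operatorname{sys}_q=1$ and $\operatorname{Vol}/\operatorname{sys}_1$ arbitrarily small. Multiply by a round $S^{p-1}$ of volume $1/\operatorname{sys}_1$. This gives a metric $g_Q$ of arbitrarily small volume on $Q=S^1\times S^{p-1}\times S^q$.

A $q$‑cycle of odd degree over $S^q$ has mass at least one, by projection to $S^1\times S^q$. A $p$‑cycle of odd degree over $S^1\times S^{p-1}$ also has mass at least one. Indeed, its slices over $S^{p-1}$ are non‑trivial 1‑cycles of $S^1\times S^q$, and the coarea inequality applies.

**A map from $\Sigma$.** Attach discs to $S^1\times S^{p-1}$ along its two factors, to obtain a complex $A\simeq S^p$. Let $P\subset A\times S^q$ be the union of $Q$ with the $(n-1)$‑skeleton. Then $P$ is simply connected, and $A\times S^q$ is obtained from it by attaching $n$‑cells.

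A cellular homotopy equivalence $\Sigma\to A\times S^q$ takes $S^p\vee S^q$ into $P$. The top cell defines an element of
$$\pi_n(A\times S^q,P)\cong H_n(A\times S^q,P;\mathbb Z).$$
This element is zero, since $H_n(A\times S^q;\mathbb Z)$ is generated by $[Q]$. So the equivalence is homotopic to a map $f\colon\Sigma\to P$.

Let $x\in H^p(P)$ and $y\in H^q(P)$ be the classes coming from the two factors of $A\times S^q$. They measure the two degrees, both on $\Sigma$ and on $Q$.

Triangulate so that $Q$ is a full, smoothly triangulated subcomplex of $P$ and $f$ is simplicial. All $n$‑simplices of $P$ lie in $Q$. None of these choices depends on $g_Q$.

**The metric.** Let $g_P$ be the standard simplicial metric on $P$. Let $u\colon P\to[0,1]$ be the piecewise linear function which is $0$ on the vertices of $Q$ and $1$ on the other vertices. Let $r\colon\{u<1\}\to Q$ be the standard deformation retraction. Put
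$$G=\psi_1(u)\,r^*g_Q+\Lambda^2\psi_2(u)\,g_P .$$
Here $\psi_1$ equals $1$ on $[0,\frac23]$ and vanishes near $1$, while $\psi_2(0)=0$ and $\psi_2$ equals $1$ on $[\frac13,1]$. Then $G=g_Q$ on $Q$.

Let $T$ be a cycle of dimension $k\in\{p,q\}$ with $|T|_G\le\frac12$. Its $g_P$‑mass in $\{u\ge\frac13\}$ is at most $\Lambda^{-k}$. By (F1) and (F2), if $\Lambda$ is large, some slice of $T$ at a level $s\in[\frac25,\frac35]$ bounds a chain $R$ in $\{\frac25\le u\le\frac35\}$ of $g_P$‑mass $O(\Lambda^{-k})$.

Write $T$ as the sum of the two cycles $T\llcorner\{u\le s\}+R$ and $T\llcorner\{u>s\}+R$. Take $\Lambda$ large in terms of $g_Q$. The first cycle then retracts to a cycle in $Q$ of $g_Q$‑mass less than one, so $x$ and $y$ vanish on it. The second cycle is a boundary by (F2).

It follows that cycles of odd degree in $\Sigma$ have $f^*G$‑mass greater than $\frac12$. The volume of $f^*G$ is at most $\operatorname{Vol}(g_Q)$ times the number of $n$‑simplices of $\Sigma$, so it is arbitrarily small. Replace $4f^*G$ by a smooth metric as in Section 2.2. ∎

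## 6. Cubes of small volume

We will force chains to cross many thin walls, each of which carries a little mass. Almost all of the volume will be concentrated where walls of complementary codimensions intersect. The next lemma removes it.

**Lemma 6.1.** *Let $\Sigma$ be as in Lemma 5.1, of dimension $n$. Let $q_a$ be semi‑metrics of volume at most one on its factors, and let $q_\Sigma$ be their orthogonal sum. Let $B$ be a closed $n$‑dimensional box, and let $\pi=(\pi_1,\dots,\pi_s)\colon B\to\Sigma$ be a smooth map such that:*

* *$\pi$ is injective on the set where it has rank $n$;*
* *near each point of $\partial B$, some $\pi_a$ is constant.*

*Then for every $\varepsilon>0$ there is a semi‑metric $q'$ on $B$, of volume at most $\varepsilon$ and equal to $\pi^*q_\Sigma$ near $\partial B$, such that*
$$|\pi_{a*}T|_{q_a}\le4|T|_{q'}$$
*for every $a$ and every $k_a$‑chain $T$ in $B$ with boundary in $\partial B$.*

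*Proof.* Let $g$ be the metric given by Lemma 5.1. On a neighbourhood $U$ of $\partial B$, the map $\pi$ has rank at most $n-2$.

Let $L$ be large. Choose a smooth function $u\colon B\to[0,L]$ which is $0$ near $\partial B$ and $L$ near $B\smallsetminus U$. Put
$$q'=\psi_1(u)\,\pi^*q_\Sigma+\psi_2(u)\,\pi^*g+du^2 .$$
Here $\psi_1=1$ on $[0,L-1]$ and $\psi_1(L)=0$, while $\psi_2(0)=0$ and $\psi_2=1$ on $[1,L]$.

On $U$ the form $q'$ has rank at most $n-1$. Outside $U$ it equals $\pi^*g$. Hence its volume is at most $\varepsilon$, whatever $L$ is.

Apply (F1) to the image of $T$ under $(\pi,u)$. We find a level $\lambda\in(1,L-1)$ such that $T_1=T\llcorner\{u>\lambda\}$ satisfies
$$|\partial\pi_*T_1|_g\le |T|_{q'}/(L-2).$$
By (F2), the cycle $\partial\pi_*T_1$ bounds a chain $R$ with $|R|_g\le K|T|_{q'}/(L-2)$, where $K$ depends only on $g$. Take $L$ so large that this forces both $|R|_g$ and $|R|_{q_\Sigma}$ to be at most $|T|_{q'}$.

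The cycle $\pi_*T_1+R$ has $g$‑mass at most $2|T|_{q'}$. Its projection to the $a$‑th sphere is either zero or the whole sphere. In the second case its $g$‑mass is at least one. So in both cases the projection has $q_a$‑mass at most $2|T|_{q'}$.

The projections of $R$ and of $\pi_*(T-T_1)$ each have $q_a$‑mass at most $|T|_{q'}$. The three projections add up to $\pi_{a*}T$. ∎

**Proposition 6.2.** *For every $n\ge3$ and $\varepsilon>0$ there is a $\mathbb Z^n$‑periodic semi‑metric $q$ on $\mathbb R^n$, with volume at most $\varepsilon$ on the unit cube, which has the following property. If $2\le k\le n-1$ and $T$ is a $k$‑chain with cellular boundary, then there is a cellular chain $T'$ with $\partial T'=\partial T$ and $|T'|\le|T|_q$.*

*Proof.* We read coordinates modulo $1$, and denote the Euclidean metric by $g_E$.

**Step 1: one system of walls.** Choose a smooth periodic function $\chi_k\colon\mathbb R^n\to[0,1]$. We require it to equal $1$ where at least $k$ coordinates lie in $[\frac13,\frac23]$, and to vanish unless at least $k$ coordinates lie in $[\frac14,\frac34]$. Put $e_k=\chi_k^2\,g_E$. This form vanishes on the $(k-1)$‑skeleton of the grid.

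For $y\in[\frac13,\frac23]^n$, the dual $(n-k)$‑faces in (F3) lie in $\{\chi_k=1\}$. By the area formula, the average over these $y$ of the number of their intersections with a $k$‑chain $T$ is at most $C|T|_{e_k}$. So if $\partial T$ is cellular, then for some $y$ the cellular chain $T'=P_yT$ satisfies
$$\partial T'=\partial T,\qquad |T'|\le C|T|_{e_k}. \tag{6.1}$$

**Step 2: many systems.** Fix a large integer $m$. Choose a family of pairwise disjoint closed intervals in $(0,1)$, containing $m^k$ intervals of *type* $k$ for each $2\le k\le n-1$. Write $k(J)$ for the type of $J$.

Let $\rho_J\colon\mathbb R\to\mathbb R$ be a smooth function which commutes with integer translations. On $[0,1]$, let it be $0$ before $J$ and $1$ after $J$, with positive derivative in the interior of $J$. Let $\varphi_J\colon\mathbb R^n\to\mathbb R^n$ apply $\rho_J$ to every coordinate. This map fixes every cellular chain. Define
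$$q_1=\sum_J\varphi_J^*\,e_{k(J)} .$$

The $J$‑th summand involves only the differentials of the coordinates that lie in $J$. It vanishes if there are fewer than $k(J)$ of them. Therefore $q_1$ can have rank $n$ only inside boxes $J_1\times\dots\times J_n$ (and their integer translates) in which every interval $J$ that occurs does so at least $k(J)$ times. Call such a box *tight* if every $J$ that occurs does so exactly $k(J)$ times.

Let us count these boxes in a unit cube. Fix the partition of the coordinates according to the intervals, and fix the types $k_1,\dots,k_s$ of those intervals. There are then at most $m^{k_1+\dots+k_s}$ boxes. The exponent is $n$ for tight boxes, and at most $n-1$ for the others. So there are at most $Cm^n$ tight boxes and at most $Cm^{n-1}$ other ones.

On each box, $q_1$ is an orthogonal sum of pull‑backs of the forms $e_k$, restricted to faces of the grid. Hence each box has volume at most one.

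**Step 3: emptying the tight boxes.** Let $B$ be a tight box, with distinct intervals $J^1,\dots,J^s$ of types $k_1,\dots,k_s$. We have $s\ge2$, because all types are less than $n$. The map $\varphi_{J^a}$ takes $B$ onto a single $k_a$‑face, which we identify with $[0,1]^{k_a}$.

Compose it with a smooth map $[0,1]^{k_a}\to S^{k_a}$ which takes $(\frac15,\frac45)^{k_a}$ diffeomorphically onto the complement of a point, and takes everything else to that point. Call the composite $\pi_a$.

The restriction of $e_{k_a}$ to the face is supported in $[\frac14,\frac34]^{k_a}$. So it descends to a semi‑metric $q_a$ of volume at most one on the sphere, and $q_1=\pi^*q_\Sigma$ on $B$. The hypotheses of Lemma 6.1 hold.

Apply that lemma, with volume bound $1/m$, in every tight box and periodically. We obtain a periodic semi‑metric $q_2$ with volume at most $Cm^{n-1}$ on the unit cube.

Now let $T$ be a $k$‑chain with cellular boundary. Split $T$ into its restrictions to the tight boxes and a remainder. We estimate the sum of the masses $|\varphi_{J*}T|_{e_k}$ over the intervals $J$ of type $k$.

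* By (2.1), the contribution of the remainder is at most its $q_1$‑mass, which equals its $q_2$‑mass.
* A tight box $B$ contributes only for the at most $n$ intervals that occur in it, since the other maps $\varphi_J$ are constant on $B$. By Lemma 6.1, each of these contributions is at most $4|T\llcorner B|_{q_2}$.

Altogether,
$$\sum_{k(J)=k}|\varphi_{J*}T|_{e_k}\le 4n\,|T|_{q_2}.$$
So one of these $m^k$ chains has $e_k$‑mass at most $4n\,m^{-k}|T|_{q_2}$. Its boundary is $\partial T$. By (6.1), there is a cellular chain $T'$ with this boundary and $|T'|\le Cm^{-k}|T|_{q_2}$.

Consequently $q=(C/m)^2q_2$ has the required property, for a suitable $C$. Its volume on the unit cube is $O(1/m)$. ∎

*Proof of Theorem 1.2.* By homothety, it suffices to find a metric of volume at most $\varepsilon D^n$ with the required property on a cube $Q=[0,D]^n$, for some integer $D$.

Take $q$ from Proposition 6.2 with volume at most $\varepsilon/3$ per unit cube, and choose $K\geq 1$ with $q\le K^2g_E$. Let $U$ be the set of points of $Q$ within distance $2$ of $\partial Q$. Put
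$$h=q+\kappa^2g_E+\Lambda^2\psi\,g_E,$$
where $0\le\psi\le1$ is smooth, equals $1$ on $U$, and vanishes at distance $3$ or more from $\partial Q$.

Choose $\kappa>0$ so that $q+\kappa^2g_E$ has volume at most $\varepsilon/2$ per unit cube. We will choose $\Lambda$ independently of $D$. The last term of $h$ then affects the volume by $O(D^{n-1})$, and the volume bound holds for large $D$.

Let $T$ be a $k$‑chain in $Q$ with boundary in $\partial Q$, and put $\mu=|T\llcorner U|$. Slice it by the distance to $\partial Q$, at a level between $1$ and $2$. This gives $T=T_0+T_1$, where $T_0$ lies in $U$ and $|\partial T_1|\le\mu$.

By (F2) there is a chain $R$ with $|R|\le C\mu$ such that $T_1+R$ has cellular boundary. By Proposition 6.2, there is a chain $T_2$ with the same boundary as $T_1+R$ and
$$|T_2|\le|T|_q+CK^k\mu .$$

The chain $T_0+R+T_2$ has boundary $\partial T$. Let $T'$ be its image under the nearest point projection to $Q$. If $\Lambda$ is large in terms of $K$ and $n$, then
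$$|T'|\le|T|_q+CK^k\mu\le|T|_q+\Lambda^k\mu\le|T|_h ,$$
where the last inequality is (2.1). ∎

## 7. Power‑law freedom

Fix a small constant $\tau=\tau(n)>0$. We say that a metric $g$ has *scale $r$* if every point is the centre of a chart, defined on the Euclidean ball $B(0,r)$, in which
$$r^{j}\,\|\partial^{j}(g-g_E)\|\le\tau\qquad\text{for }j=0,1,2 .$$
We take $\tau$ so small that this implies $\frac12g_E\le g\le2g_E$ in these charts, $|\sec|\le r^{-2}$, and injectivity radius at least $r/10$. Every smooth metric on a closed manifold has some scale.

**Lemma 7.1.** *There are constants $\beta,\eta\in(0,\frac12)$, depending only on $n\ge3$, with the following property. If $g$ has scale $r$ on a closed $n$‑manifold $M$, then there is a metric $g'$ of scale $\eta r$ such that*
$$\tfrac12\operatorname{Vol}(g)\le\operatorname{Vol}(g')\le(1-\beta)\operatorname{Vol}(g)$$
*and $\operatorname{sys}_k(M,g')\ge\operatorname{sys}_k(M,g)$ for all $2\le k\le n-1$.*

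*Proof.* Fix a metric $h$ as in Theorem 1.2, with $\varepsilon=2^{-n-2}$, and extend it to a neighbourhood of the cube.

Choose a maximal $r/2$‑separated set in $M$. It has at least $c\operatorname{Vol}(g)/r^n$ points, with $c=c(n)$. In the chart at each of these points, take a cube $Q$ of Euclidean diameter $r/20$ centred at the origin. Transport $h$ to $Q$ by a homothety, scaling it by the same factor as $g_E$. Put
$$g'=2\psi_1h+\psi_2g .$$
Here $\psi_1$ equals $1$ on $Q$ and is supported in a thin neighbourhood of $Q$. The function $\psi_2$ equals $1$ outside the interior of $Q$, and vanishes in $Q$ away from a thin layer along $\partial Q$. The modified regions lie in the balls $B(0,r/20)$, and they are at $g$‑distance at least $r/3$ from each other.

**Volume.** Let $v$ be the Euclidean volume of $Q$. The $g$‑volume of $Q$ is at least $2^{-n/2}v$. Its volume in the metric $2h$ is at most a quarter of this number.

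We fix the cut‑off functions once and for all, up to homothety, with layers so thin that the $g'$‑volume of each modified region is at most $2^{-n/2}v/2$. Each cube then lowers the volume by at least $2^{-n/2}v/2$. This gives the upper bound.

The chart balls $B(0,r/6)$ are disjoint, and the modified region occupies at most a fraction $2^n(6/20)^n<\frac12$ of each. This gives the lower bound.

**Systoles.** We have $g'\ge g$ outside the cubes and $g'\ge2h$ inside them. Given a $k$‑cycle $T$, replace each $T\llcorner Q$ by the chain $T'$ provided by Theorem 1.2. This does not change the homology class, and
$$|T'|_g\le2^{k/2}|T'|\le|T\llcorner Q|_{2h}\le|T\llcorner Q|_{g'} .$$
So the new cycle has $g$‑mass at most $|T|_{g'}$.

**Scale.** Consider a point within distance $r/10$ of a modified region, and work in the chart in which that modification was made. Near the point, the eigenvalues of $g'$ are bounded above and below, and $r^j\partial^jg'$ is bounded for $j\le2$. All these bounds depend only on $n$.

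Make an affine change of coordinates so that $g'=g_E$ at the point. The required estimates then hold on a ball of radius $\eta r$, for a small $\eta=\eta(n)$. At all other points, restrict the old chart. ∎

*Proof of Theorem 1.3.* Start from any metric $h_0$ on $M$, of scale $r$ say. Iterating Lemma 7.1 gives metrics $h_j$ of scale $\eta^jr$. Put $\lambda_j=10/(\eta^jr)$ and $g_j=\lambda_j^2h_j$.

The metrics $g_j$ have bounded geometry. Their volumes $V_j$ tend to infinity, since $V_{j+1}\ge\frac12\eta^{-n}V_j$.

Let $\theta=\log(1-\beta)/\log\eta$, which lies in $(0,1)$. With constants depending on $h_0$ but not on $j$, we have
$$V_j\le C\lambda_j^{\,n-\theta},\qquad \operatorname{sys}_k(M,g_j)\ge c\lambda_j^{\,k}\quad(2\le k\le n-1).$$
Therefore $\operatorname{sys}_k(M,g_j)\ge cV_j^{k/(n-\theta)}$. Since
$$\frac{k}{n-\theta}\ge\frac kn+\frac{2\theta}{n^2},$$
the theorem holds with $\alpha=\theta/n^2$, after discarding finitely many of the metrics. ∎

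*Proof of Corollary 1.4.* If $p,q\ge2$, Theorem 1.3 gives $\operatorname{sys}_p\operatorname{sys}_q\ge V_j^{1+2\alpha}$.

If $p=1$ or $q=1$, Theorem 1.1 gives $\operatorname{sys}_p\operatorname{sys}_q\ge cV_j\log V_j$, so $M$ is free. In this case the main theorem of [ABG] states that metrics of bounded geometry satisfy $\operatorname{sys}_1\operatorname{sys}_{n-1}\le C(n,\varepsilon)\operatorname{Vol}^{1+\varepsilon}$ for every $\varepsilon>0$. This excludes a power law. ∎
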